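\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wl}[1]{\langle #1\rangle}
\title[Limit interfaces for the fractional Allen--Cahn equation]{Integral limit interfaces for the fractional\\ Allen--Cahn equation with $1/2\le s<1$}
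\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}
\begin{minipage}{140mm}
\textbf{Abstract:} For $1/2\le s<1$ and in every dimension, critical points of the fractional Allen--Cahn functional with bounded normalized energy concentrate on a stationary integral varifold. This is the nonlocal counterpart of the Hutchinson--Tonegawa theorem, and it needs neither minimality nor stability. We also obtain the sharp lower energy bound for arbitrary solutions. Modica's gradient inequality is replaced by a pressure identity. It comes from slicing superlevel sets into intervals and evaluating the equation at their endpoints, as in recent work on the Lane--Emden conjecture. The nonnegative density in this identity forces one-dimensional layers when $s>1/2$, and keeps the layers apart when $s=1/2$.

\medskip
\textbf{MSC Classification (2020):} Primary 35R11; Secondary 35B25, 49Q15, 49Q20.
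\end{minipage}
\end{center}

\section{Introduction}

Let $n\ge2$ and $1/2\le s<1$, and put
\[
 K(z)=c_{n,s}|z|^{-n-2s},\qquad \delta_zu(x)=u(x+z)-u(x),\qquad
 Lu=-\operatorname{PV}\!\int\delta_zu\,K(z)\,dz,
\]
with $c_{n,s}$ chosen so that $L=(-\Delta)^s$. Fix $W\in C^3([-1,1])$ with
\[
 W>0\ \text{on }(-1,1),\qquad W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0.
\]
A \emph{solution} in an open set is a Borel function $u:\R^n\to[-1,1]$ that satisfies $Lu+W'(u)=0$ there in distributions. Its kinetic and total energy densities are
\[
 \cK_u=\frac14\int(\delta_zu)^2K(z)\,dz,\qquad \cE_u=\cK_u+W(u).
\]
By \cite[Theorems~2.4 and~2.7]{CS2} there is an increasing solution $\phi$ on $\R$ with
\begin{equation}\label{layer}
 \phi(0)=0,\qquad\phi(\pm\infty)=\pm1,\qquad
 c\le(1+|r|)^{1+2s}\phi'(r)\le C.
\end{equation}
The normalizing factor and the surface tension are
\[
 \lambda(R)=1,\quad\sigma=\int_\R\cE_\phi\quad(s>\tfrac12);\qquad
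 \lambda(R)=\log R,\quad\sigma=\frac2\pi\quad(s=\tfrac12).
\]

\begin{theorem}\label{main}
Let $\Omega\subset\R^n$ be open and $\varepsilon_i\downarrow0$. Let $u_i:\R^n\to[-1,1]$ satisfy
\[
 \varepsilon_i^{2s}(-\Delta)^su_i+W'(u_i)=0\quad\text{in }\Omega,
\]
and suppose that the measures
\[
 \mu_i=\frac{\varepsilon_i^{2s}\cK_{u_i}+W(u_i)}{\varepsilon_i\lambda(1/\varepsilon_i)}\,dx
\]
are bounded on compact subsets of $\Omega$. Then there are a subsequence and a stationary integral $(n-1)$-varifold $V$ in $\Omega$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu_i\rightharpoonup\sigma\|V\|$, and the kinetic part of $\mu_i$ converges to $\sigma\|V\|/(2s)$.
\item $|u_i|\to1$ locally uniformly on $\Omega\setminus\spt\|V\|$. For each $t\in(-1,1)$, the sets $\{u_i=t\}$ converge to $\spt\|V\|$ locally in the Hausdorff sense.
\item $u_i\to u_0$ in $L^1_{\rm loc}(\Omega)$, where $u_0\in BV_{\rm loc}(\Omega;\{\pm1\})$. Up to an $\cH^{n-1}$-null set, the multiplicity of $V$ is odd on $\partial^*\{u_0=1\}$ and even elsewhere.
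\end{enumerate}
\end{theorem}

The exterior values of $u_i$ are arbitrary in $[-1,1]$, and $W$ need not be even. There is no hypothesis on the second variation, and the energies are not assumed to converge to the perimeter of the limit phase.

The second result needs no upper energy bound. It says that one transition point already costs the energy of a full hypersurface.

\begin{theorem}\label{density}
For each $b\in(0,1)$ there is $c=c(n,s,W,b)>0$ such that every solution in $B_{2R}$ with $R\ge4$ and $|u(0)|\le b$ satisfies
\[
 \int_{B_R}W(u)\ge cR^{n-1},\qquad \int_{B_R}\cE_u\ge cR^{n-1}\lambda(R).
\]
\end{theorem}

\begin{corollary}\label{entire}
Every solution in $\R^n$ other than the constants $\pm1$ satisfies
\[
 \liminf_{R\to\infty}\frac1{R^{n-1}\lambda(R)}\int_{B_R}\cE_u\ge\sigma\,|B_1^{n-1}|.
\]
\end{corollary}

The planar layers $\phi(x\cdot e)$ attain this constant.

\subsection{Earlier results and the present range}
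For $s=1$, Theorem~\ref{main} is due to Hutchinson and Tonegawa~\cite{HT}. Their proof relies on a local form of Modica's inequality $|\nabla u|^2\le2W(u)$ \cite{Modica}, which gives a monotonicity formula with exponent $n-1$. Recent extensions to other local energies include \cite{CDL,DRP}. For $s<1/2$, Millot, Sire and Wang~\cite{MSW} showed that arbitrary critical points converge to stationary nonlocal minimal surfaces. There the monotonicity formula of the extension problem, whose exponent is $n-2s$, matches the size of the energy.

For $s\ge1/2$ it no longer does. The energies $\Gamma$-converge to a multiple of the perimeter \cite{ABS,SV1}, and minimizers satisfy density estimates \cite{SV2}. Cabr\'e and Cinti~\cite{CC} proved the upper bound $CR^{n-1}\lambda(R)$ for minimizers, whereas their lower bound for general solutions is $cR^{n-2s}$. Inequalities of Modica type were found in dimension one \cite{CSM,CS1}. At $s=1/2$, rectifiable concentration sets were obtained by Millot and Sire~\cite{MS} for vector-valued maps of bounded energy and by Kumar~\cite{Kumar} for the scalar equation; these results do not give integer multiplicity in the logarithmic regime. We know of no earlier version of Theorem~\ref{main} for any $s\in[1/2,1)$. For comparison, integrality can fail for the complex Ginzburg--Landau equation, which has the same logarithmic scaling as the case $s=1/2$ \cite{PS}.

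\subsection{Method and organization}
The interval pressure argument was introduced in \cite{OpenAI} for the Lane--Emden conjecture. Mei and Wei~\cite{MW} carried it to Riesz kernels. Our starting point is its form for radial decreasing kernels in the work of Hu, Long and Zou~\cite{HLZ}. One slices superlevel sets into intervals on parallel lines, uses the equation at the endpoints, and obtains a sign because the force between two intervals follows the order of their midpoints. The same sign underlies continuous Steiner symmetrization \cite{Brock}.

In those Lane--Emden arguments long intervals are rare and can be discarded. Here they are the bulk phases, and their endpoints carry the energy. We keep them by introducing a depth threshold that varies with the level $t$ through $\phi^{-1}(t)$. The use of the inverse profile is related to the treatment of optimal profiles by Alberti and Bellettini~\cite{AB}. With this threshold, each normal component of the stress tensor equals a nonnegative density up to a controlled error (Proposition~\ref{pressure}). We then use the size of this density as well as its sign.

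Sections~\ref{sec:local} and~\ref{sec:stress} contain local estimates and the weak limits of the stress tensor. The pressure identity is proved in Section~\ref{sec:interval}. Section~\ref{sec:rigid} shows that vanishing pressure forces planar layers when $s>1/2$. Theorem~\ref{density} is proved in Section~\ref{sec:density}. Section~\ref{sec:integral} uses the pressure to separate the layers when $s=1/2$, and finishes the proof of Theorem~\ref{main}.

\section{Local estimates and the extension monotonicity formula}\label{sec:local}

Fix $b\in[3/4,1)$ so close to one that $W''>0$ on $b\le|t|\le1$, and put
\[
 Z=\{|u|\le b\},\qquad\Theta(x,r)=r^{1-n}\int_{B_r(x)}W(u).
\]
Constants depend on $n,s,W,b$ unless indicated otherwise. We drop the subscript $u$ from $\cK$ and $\cE$.

\begin{lemma}\label{pointwise}
If $u$ is a solution in $B_4(x)$, then
\begin{equation}\label{harnack}
 \|\nabla u\|_{C^1(B_1(x))}+\int_{|z|>1}|\delta_zu(x)|K(z)\,dz+\cE(x)\le C(1-|u(x)|).
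\end{equation}
If $u$ is a solution in a ball $B_r(x)$ disjoint from $Z$, then $1-|u(x)|\le Cr^{-2s}$.
\end{lemma}
\begin{proof}
Suppose $u(x)\ge0$; the other sign is symmetric. Then $w=1-u$ is nonnegative on $\R^n$ and solves $Lw=dw$ with $d$ bounded. The Harnack inequality for such equations \cite[Lemma~4.9]{CS1} gives $\sup_{B_3(x)}w\le Cw(x)$. A fixed nonnegative bump $\zeta$ supported in $B_{1/2}(x)$ has $L\zeta(x+z)\le-cK(z)$ for $|z|>1$. Testing with it gives $\int_{|z|>1}w(x+z)K(z)\,dz\le Cw(x)$. The interior H\"older and Schauder estimates with this tail \cite[Section~2]{RS}, iterated in $Lw=W'(1-w)$, give $\|w\|_{C^2(B_1(x))}\le Cw(x)$. These bounds imply \eqref{harnack}.

In the second case $Lw+cw\le0$ in $B_r(x)$. Compare $w$ with $2-2\zeta((\cdot-x)/r)+Cr^{-2s}$, where now $\zeta\in C_c^\infty(B_{1/2})$ and $0\le\zeta\le1=\zeta(0)$.
\end{proof}

In particular, $W(u)\ge c$ within distance $c$ of $Z$. The truncation $\bar u=\max\{-1,\min\{1,u/b\}\}$ satisfies
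\begin{equation}\label{trunc}
 |\nabla u|^2+(u-\bar u)^2+|\nabla\bar u|\le CW(u).
\end{equation}

Let $U$ be the Caffarelli--Silvestre extension of $u$, with its usual constant $d_s$. Cabr\'e and Cinti \cite[Section~3]{CC} proved that
\begin{equation}\label{mono}
 \Phi(r)=r^{2s-n}\Big(\frac{d_s}2\int_{B_r^+}y^{1-2s}|\nabla U|^2+\int_{B_r}W(u)\Big)
 \quad\text{obeys}\quad r\Phi'(r)\ge2s\,r^{2s-1}\Theta(0,r).
\end{equation}
Their proof is the Pohozaev identity on $B_r^+$, so it needs the equation only near $\overline{B_r}$.

\begin{lemma}\label{scales}
There is $r_0$ such that every solution in $B_{2r}(x)$ with $r\ge r_0$ satisfies
\begin{align}
 \int_{B_{r/2}(x)}\cE&\le C\lambda(r)r^{n-1}\Theta(x,r)+Cr^{n-2s},\label{upper}\\
 \int_1^{r/6}\varrho^{2s-1}\Theta(x,\varrho)\,\frac{d\varrho}\varrho&\le Cr^{2s-n}\int_{B_r(x)}\cE+C,\label{logsum}\\
 r^{2s-1}\lambda(r)\Theta(x,r)&\ge c\log\log r\qquad\text{if }x\in Z.\label{start}
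\end{align}
\end{lemma}
\begin{proof}
Take $x=0$. For $6\le\varrho\le r$ let $N(\varrho)=\iint_{B_\varrho\times B_\varrho}(u(y)-u(y'))^2K(y-y')$. Pairs at distance at most one contribute at most $C\int_{B_\varrho}|\nabla u|^2$. For the other pairs use
\[
 (u(y)-u(y'))^2\le C|\bar u(y)-\bar u(y')|+CW(u(y))+CW(u(y'))
\]
and $\int_{1<|z|<2\varrho}|z|K\le C\lambda(\varrho)$. By \eqref{trunc},
\begin{equation}\label{seminorm}
 N(\varrho)\le C\lambda(\varrho)\varrho^{n-1}\Theta(0,\varrho),
\end{equation}
and \eqref{upper} follows.

Write $u$ as its mean over $B_\varrho$ plus $u_1+u_2$, using a cutoff that equals one on $B_{\varrho/3}$ and is supported in $B_{\varrho/2}$. By the fractional Poincar\'e inequality, the extension of the inner part $u_1$ has energy at most $CN(\varrho)$. The bounded function $u_2$ vanishes on $B_{\varrho/3}$. The Poisson formula therefore bounds the gradient of its extension by $Cy^{2s-1}\varrho^{-2s}$ on $B_{\varrho/6}^+$. Hence, for $\Lambda\ge6$,
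\begin{equation}\label{phiupper}
 \Phi(\varrho/\Lambda)\le C(\varrho/\Lambda)^{2s-n}\Big(N(\varrho)+\int_{B_\varrho}W(u)\Big)+C\Lambda^{-4s}.
\end{equation}
With $\Lambda=6$ and \eqref{mono}, this gives \eqref{logsum}.

If $0\in Z$, then $\Phi(1)\ge c$. Fix $\Lambda$ so that the last term of \eqref{phiupper} is at most $c/2$. By \eqref{seminorm},
\[
 \varrho^{2s-1}\lambda(\varrho)\Theta(0,\varrho)\ge c\,\Phi(\varrho/\Lambda)\ge c\qquad(\Lambda\le\varrho\le r).
\]
Inserting this in \eqref{mono} gives $\Phi(r/\Lambda)\ge c\log\log r$. The same display at $\varrho=r$ now proves \eqref{start}.
\end{proof}

\section{The stress tensor and its weak limits}\label{sec:stress}

\subsection{The virial identity and normalized sequences}
Let $X$ be a smooth vector field with compact support in the set where $u$ is a solution. Multiply the equation by $X\cdot\nabla u$, symmetrize, and integrate by parts on $\{|z|>\epsilon\}$. The boundary term is $O(\epsilon^{2-2s})$, and we obtain
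\begin{equation}\label{virial}
 \int W(u)\dv X+\frac14\iint(\delta_zu)^2\big\{K(z)\dv X(x)+\dv_z\big(K(z)\,\delta_zX(x)\big)\big\}\,dz\,dx=0.
\end{equation}
The expression in braces is bounded by $C\|DX\|_\infty K(z)$. It vanishes unless $x$ or $x+z$ lies in $\spt X$. Freezing $DX$ at $x$ turns the left side into $\int T:DX$, where
\begin{equation}\label{tensor}
 T=W(u)\Id+\frac14\int(\delta_zu)^2\,(2K\Id+z\otimes\nabla K)\,dz,\qquad|T|\le C\cE.
\end{equation}

\begin{definition}\label{normalized}
Let $R_i\to\infty$ and $a_i>0$. Suppose that, for each $\Omega'\Subset\Omega$, the function $u_i$ is a solution in $R_i\Omega'$ when $i$ is large. For a density $f$ computed from $u_i$, put $[f]_i(x)=a_i^{-1}R_if(R_ix)$. The sequence is \emph{normalized} on $\Omega$ if $a_iR_i^{2s-1}\to\infty$, if $[\cE]_i$ is bounded in $L^1_{\rm loc}(\Omega)$, and, when $s=1/2$, if $[W(u)]_i\to0$ in $L^1_{\rm loc}(\Omega)$.
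\end{definition}

We pass to subsequences freely and write $\wl f$ for the weak limit of $[f]_i\,dx$. Put $\mu=\wl\cE$ and $\sT=\wl T$. An integral in the original variables is \emph{negligible} if it is $o(a_iR_i^{n-1})$. Terms of size $O(R_i^{n-2s})$ are negligible. Moving the mass of $f$ by a distance bounded independently of $i$ does not change $\wl f$.

\begin{lemma}\label{limits}
A normalized sequence has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\dv\sT=0$, and $|\sT|+\wl{|\nabla u|}+\wl{1-|u|}\le C\mu$.
\item $\mu\Id-\sT$ is positive semidefinite, with trace $2s\wl\cK$.
\item Each point of $\spt\mu$ is a limit of points $x_i$ with $|u_i(R_ix_i)|\le b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use $X=R_iY(\cdot/R_i)$ in \eqref{virial}. For small $\tau$, freezing $DX$ costs $O(\tau a_iR_i^{n-1})$ on $|z|\le\tau R_i$ and a negligible amount elsewhere. Hence $\dv\sT=0$. Next,
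\[
 L(1-u^2)=2uW'(u)+4\cK\le-c(1-|u|)+C\cE.
\]
Test with $\zeta(\cdot/R_i)\ge0$; the left side is negligible. Together with \eqref{harnack} this proves (i).

For $\zeta\in C_c^\infty(\Omega)$ let $v_i=\zeta(\cdot/R_i)u_i$. The difference $\delta_zv_i-\zeta(\cdot/R_i)\delta_zu_i$ has squared norm $O(R_i^{n-2s})$ in $L^2(K\,dz\,dx)$. Differentiating $\int(1-\cos\xi\cdot z)K\,dz=|\xi|^{2s}$ under linear changes of variable gives
\[
 \int(1-\cos\xi\cdot z)(K\Id+z\otimes\nabla K)\,dz=-2s|\xi|^{2s-2}\xi\otimes\xi.
\]
Plancherel's theorem then yields
\begin{equation}\label{fourier}
 \int\zeta^2\,d(\mu\Id-\sT)=\lim_i\frac s{a_iR_i^{n-1}}\int|\xi|^{2s-2}\,\xi\otimes\xi\,|\widehat v_i|^2\,d\xi.
\end{equation}
This proves (ii), the trace being read from \eqref{tensor}. Part (iii) follows from Lemma~\ref{pointwise}, since $\cE=O(R_i^{-2s})$ at distances comparable to $R_i$ from $Z$.
\end{proof}

\subsection{Flat limits}
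For a unit vector $e$ write $z=z'+z_ee$ with $z'\perp e$, and put $P_e=\Id-e\otimes e$. A normalized sequence on $\R^n$ is \emph{flat} if
\[
 \mu=\theta\,\cH^{n-1}|_{e^\perp},\qquad\sT=P_e\,\mu,\qquad\theta>0.
\]
For $x'$ in the unit disc $B_1'$ of $e^\perp$, let $S_i(x')=\{R_ix'+re:|r|<R_i\}$. Define
\[
 \cK^e=\frac14\int(\delta_{z_ee}u)^2K\,dz=\frac{c_{1,s}}4\int_\R\frac{(\delta_{re}u)^2}{|r|^{1+2s}}\,dr,\qquad
 \cK^\perp=\int_{e^\perp}\frac{(\delta_{z'}u)^2}{|z'|^{n-1+2s}}\,dz'.
\]

\begin{lemma}\label{flat}
For a flat sequence, $\wl{\cK^\perp}=\wl{|\cK-\cK^e|}=0$, and
\[
 a_i^{-1}\int_{S_i(x')}\cE\longrightarrow\theta\quad\text{in measure on }B_1'.
\]
\end{lemma}
\begin{proof}
The trace of \eqref{fourier} over $e^\perp$ vanishes. By H\"older's inequality, $\int|\xi'|^{2s}|\widehat v_i|^2$ is then negligible, which gives $\wl{\cK^\perp}=0$. We have $\delta_zu(x)-\delta_{z_ee}u(x)=\delta_{z'}u(x+z_ee)$. Thus, by Cauchy--Schwarz,
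\begin{equation}\label{replace}
 \int_{B_{\Lambda R_i}}\int\big|(\delta_zu)^2-(\delta_{z_ee}u)^2\big|K\,dz\,dx\quad\text{is negligible for each fixed }\Lambda.
\end{equation}

Choose $\zeta\in C_c^\infty(-1,1)$ equal to one near zero, and put $g_i(x')=\int\zeta(r)[\cK^e+W(u)]_i(x'+re)\,dr$. Then $g_i\rightharpoonup\theta$. For $Y\in C_c^\infty(B_2';e^\perp)$, use $X=R_i\zeta(x_e/R_i)Y(x'/R_i)$ in \eqref{virial} and replace $(\delta_zu)^2$ by $(\delta_{z_ee}u)^2$. The second term in braces is a divergence in $z'$, so its integral is now zero. By \eqref{replace},
\[
 \Big|\int g_i\dv Y\Big|\le o(1)\|DY\|_\infty\quad\text{uniformly in }Y.
\]

The rest is Allard's strong constancy argument \cite{Allard86}. By duality, $\nabla g_i=\dv A_i$ in $B_2'$ with matrix measures $A_i$ of mass $o(1)$. After a sufficiently fine mollification we may treat $g_i$ and $A_i$ as smooth. For $\eta\in C_c^\infty(B_2')$,
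\[
 \eta(g_i-\theta)=\Delta^{-1}\dv\dv(\eta A_i)+\Delta^{-1}\dv\big((g_i-\theta)\nabla\eta-A_i\nabla\eta\big).
\]
The first term tends to zero in measure by the weak $(1,1)$ Calder\'on--Zygmund bound. The second is a locally integrable kernel convolved with measures that have fixed compact support and bounded mass and tend weakly to zero. It therefore tends to zero in $L^1_{\rm loc}$. Thus $g_i\to\theta$ in measure. By \eqref{replace} and $\spt\mu=e^\perp$, the function in the statement differs from $g_i$ by $o(1)$ in $L^1(B_1')$.
\end{proof}

\section{Interval estimates and the pressure identity}\label{sec:interval}

\subsection{Two sets on parallel lines}
Let $j\in C^1(\R)$ be even, nonincreasing on $[0,\infty)$ and supported in $[-\ell,\ell]$. Put $\omega(r)=\int_r^\infty j$. Consider an open set $E\subset(-4\ell,4\ell)$ with a threshold $\rho_E\in[\ell,3\ell]$, and let $d_E=\operatorname{dist}(0,E^c)$. Call $E$ \emph{deep} if $d_E>\rho_E$. If $0<d_E\le\rho_E$, set $\chi_E=1$ and let $X_E$ be a point of $E^c$ nearest to zero. Otherwise set $\chi_E=X_E=0$.

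For two such sets with $\rho_E\le\rho_F$, put $\omega_0=\omega(\rho_F-\rho_E)$ and
\begin{equation}\label{Q}
\begin{split}
 Q={}&\one_E(0)\,j*\one_{F^c}(0)+\one_{F^c}(0)\,j*\one_E(0)
 -\iint_{(E\times F^c)\cap\{rr'<0\}}|j'(r-r')|\,dr\,dr'\\
 &+\omega_0\big(\one_F(0)-\one_E(0)\big)\\
 &-\chi_E\big(j*\one_{F^c}(X_E)-\omega_0\big)+\chi_F\big(j*\one_E(X_F)-\omega_0\big).
\end{split}
\end{equation}
This is the rate of change of $\iint_{E\times F^c}j+\omega_0(|F|-|E|)$ when the two lines are stretched at $X_E$ and $X_F$. The first two rows will produce the stress tensor. The equation will cancel the endpoint terms in the third. For intervals $I,J$ with midpoints $m_I,m_J$, write
\[
 \Gamma(I,J)=-\iint_{I\times J}j'(r-r')\,dr\,dr'.
\]

\begin{lemma}\label{interval}
One has $Q\ge0$. If neither set is deep, then
\begin{equation}\label{gain1}
 Q\ge\sum_{m_Im_J<0}|\Gamma(I,J)|,
\end{equation}
where $I$ and $J$ run over the components of $E$ and $F$. If exactly one set is deep, then
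\begin{equation}\label{gain2}
 Q\ge|\omega(d_F-d_E)-\omega(\rho_F-\rho_E)|.
\end{equation}
\end{lemma}
\begin{proof}
Define
\[
 \mathcal B(A,A')=\iint_{A\times A'}j'(r-r')\big(\one_{\{r>X_E\}}-\one_{\{r'>X_F\}}\big)\,dr\,dr'.
\]
The integrand has compact support, and $\mathcal B(A,\R)=-j*\one_A(X_F)$, $\mathcal B(\R,A)=-j*\one_A(X_E)$. With both cuts at zero, $\mathcal B(E,F^c)$ would be the last term in the first row of \eqref{Q}. Moving the first cut inside $E$ to $X_E$ adds $j*\one_{F^c}(0)-j*\one_{F^c}(X_E)$. Moving the second inside $F$ changes nothing. Let $D_E=\one_E(0)-\chi_E$, which is one exactly when $E$ is deep, and define $D_F$ likewise. Then
\[
 Q=\mathcal B(E,F^c)-D_E\mathcal B(\R,F^c)-(1-D_F)\mathcal B(E,\R)+\omega_0(D_F-D_E).
\]

\emph{Neither set is deep.} Here $X_E\notin E$ and $X_F\notin F$, so
\[
 Q=-\mathcal B(E,F)=\sum_{I,J}\big(\one_{\{I>X_E\}}-\one_{\{J>X_F\}}\big)\Gamma(I,J).
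\]
By the nearest-point rule, a component to the right of its cut has midpoint $\ge0$, and one to the left has midpoint $\le0$. As a function of $m_I-m_J$, the integral $\iint_{I\times J}j(r-r')$ is a convolution of three symmetric decreasing functions, and is itself symmetric decreasing. Thus $\Gamma(I,J)\ge0$ if $m_I\ge m_J$, and $\Gamma(I,J)\le0$ if $m_I\le m_J$. Every summand is nonnegative, and \eqref{gain1} follows.

\emph{Both sets are deep.} Both cuts are at zero, and $Q=-\mathcal B(E^c,F^c)$ has a nonnegative integrand.

\emph{Only $F$ is deep.} Now $Q=\mathcal B(E,F^c)+\omega_0$ and $X_F=0$. After reflection, $X_E=d_E$. The negative part of $F^c$ lies below $-\ell$ and does not contribute. Only pairs with $r\le d_E<d_F\le r'$ remain, so $\mathcal B(E,F^c)\ge-\omega(d_F-d_E)$. Since $d_F-d_E>\rho_F-\rho_E$, this is \eqref{gain2}.

\emph{Only $E$ is deep.} Now $Q=\mathcal B(E^c,F)+\int j-\omega_0$ and $X_E=0$. After reflection, $X_F=d_F$. Only points $r\ge d_E>\ell$ of $E^c$ contribute. They interact only with $r'>0$, and $(0,d_F)\subset F$. Therefore
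\[
 \mathcal B(E^c,F)=-\int_{E^c\cap(0,\infty)}j(r-d_F)\,dr\ge-\omega(d_E-d_F).
\]
It follows that $Q\ge\omega(d_F-d_E)-\omega_0$. Since $d_F-d_E<\rho_F-\rho_E$, this is again \eqref{gain2}.
\end{proof}

\subsection{Integration over levels and lines}
Fix a smooth nonincreasing $\psi$ that equals one on $[0,1/2]$, is positive on $[0,1)$ and vanishes on $[1,\infty)$. For $\ell\ge4$ put
\[
 K_\ell(z)=K(z)\psi(|z|/\ell),\qquad\phi_\ell(r)=\sgn r+(\phi(r)-\sgn r)\psi(|r|/\ell).
\]
Let $L_\ell$ and $T_\ell$ be defined with $K_\ell$ in place of $K$. By \eqref{layer} and \eqref{harnack}, $\|\phi_\ell-\phi\|_{C^2}\le C\ell^{-2s}$. Regarding $\phi_\ell$ as a function of $x\cdot e$, we get
\begin{equation}\label{approx}
 |L_\ell\phi_\ell+W'(\phi_\ell)|\le C\ell^{-2s},\qquad|L_\ell u+W'(u)|\le C\ell^{-2s}
\end{equation}
wherever $u$ is a solution. The map $\phi_\ell:(-\ell,\ell)\to(-1,1)$ has an increasing inverse $h$.

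To a point $x$ and a level $t\in(-1,1)$ associate
\[
 \{r\in(-4\ell,4\ell):u(x+re)>t\}\quad\text{with threshold}\quad\rho(t)=2\ell-h(t).
\]
Denote its data by $d(x,t)$, $\chi(x,t)$ and $X(x,t)$, choosing the left endpoint in a tie. They are Borel, because the two exit distances are lower semicontinuous. For $y=x+z'$ with $0\ne z'\perp e$, let $Q(x,t;y,t')$ be the quantity \eqref{Q} for the two associated sets and $j(r)=K_\ell(z'+re)$. The set with the higher level plays the role of $E$. The \emph{pressure density} is
\[
 q_\ell(x)=\int_{e^\perp}\int_{-1}^1\int_{-1}^1Q(x,t;x+z',t')\,dt\,dt'\,dz'\ge0.
\]
Let $q_\ell^-$ be the same density for $-u$ and the potential $W(-\,\cdot)$. This change leaves $T_\ell$ unaltered.

\begin{proposition}\label{pressure}
Let $0\le\eta\le1$ be Lipschitz with compact support, and let $u$ be a solution in the $10\ell$-neighborhood of $\spt\eta$. Then
\begin{equation}\label{pressureid}
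 \Big|\int\eta\,(q_\ell-2T_\ell e\cdot e)\Big|\le C\big(\ell^{1-2s}+\ell\lambda(\ell)\operatorname{Lip}\eta\big)\,\mathcal N,
 \qquad\mathcal N=\int_{\spt\eta+B_{5\ell}}(1-|u|).
\end{equation}
The same holds for $q^-_\ell$.
\end{proposition}
\begin{proof}
\emph{Integration over the levels.} Fix $x$ and $y=x+z'$. For $v,v'\in[-1,1]$, the set $\{v'\le t<t'<v\}$ has area $(v-v')_+^2/2$. The first row of \eqref{Q} therefore integrates to
\begin{align*}
 \Pi={}&\frac12\int\big[(u(x)-u(y+re))^2+(u(y)-u(x+re))^2\big]j(r)\,dr\\
 &-\frac12\iint_{rr'<0}(u(x+re)-u(y+r'e))^2|j'(r-r')|\,dr\,dr'.
\end{align*}
The second row integrates to $\Psi_{z'}(u(x))+\Psi_{z'}(u(y))$, where
\[
 \Psi_{z'}(v)=\iint_{t<v<t'}\omega(h(t')-h(t))\,dt\,dt'\ge0,\qquad\Psi_{z'}(\pm1)=0.
\]
By the layer-cake formula,
\[
 \Psi_{z'}'(t)=\int_t^1\omega(h(t')-h(t))\,dt'-\int_{-1}^t\omega(h(t)-h(t'))\,dt'=\int\big(\phi_\ell(h(t)+r)-t\big)j(r)\,dr.
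\]
Suppose $\chi(x,t)=1$, and let $p=x+X(x,t)e$, so that $u(p)=t$. The set at $(x,t)$ acts as $E$ for $t'<t$ and as $F$ for $t'>t$. Its terms in the third row, integrated in $t'$, give
\[
 G_{z'}(x,t)=\int\big(u(p+z'+re)-\phi_\ell(h(t)+r)\big)j(r)\,dr.
\]
Altogether,
\begin{equation}\label{levels}
\begin{split}
 \iint Q\,dt\,dt'={}&\Pi+\Psi_{z'}(u(x))+\Psi_{z'}(u(y))\\
 &+\int\chi(x,t)G_{z'}(x,t)\,dt+\int\chi(y,t)G_{-z'}(y,t)\,dt.
\end{split}
\end{equation}

\emph{Integration over the lines.} Multiply \eqref{levels} by $\eta(x)$, integrate over $x$ and $|z'|>\epsilon$, and let $\epsilon\downarrow0$. The left side increases to $\int\eta q_\ell$. In $\Pi$, move the weight to one of the two points at which $u$ is evaluated. Since $\cK\le C(1-|u|)$, this costs at most $C\ell\operatorname{Lip}\eta\,\mathcal N$. Given $r-r'=z_e$, the condition $rr'<0$ leaves an interval of length $|z_e|$. The main term is thus
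\[
 \frac12\iint\eta\,(\delta_zu)^2(2K_\ell+z_e\partial_eK_\ell)\,dz\,dx=2\int\eta\,\big(T_\ell e\cdot e-W(u)\big).
\]

In the remaining terms attached to $y$, change variables from $(x,z')$ to $(y,-z')$. The weight changes by at most $|z'|\operatorname{Lip}\eta$. By \eqref{approx}, $\int\Psi'_{z'}(t)\,dz'=W'(t)+O(\ell^{-2s})$, and this integral converges absolutely. Integrating from the nearer well gives
\[
 \int\Psi_{z'}(v)\,dz'=W(v)+O\big(\ell^{-2s}(1-|v|)\big).
\]
So the two $\Psi$ terms contribute $2\int\eta W(u)$, up to an error allowed in \eqref{pressureid}.

\emph{Cancellation at the endpoints.} Since $u(p)=t=\phi_\ell(h(t))$, the $C^2$ bounds and \eqref{approx} give, uniformly,
\[
 \lim_{\epsilon\downarrow0}\int_{|z'|>\epsilon}G_{z'}\,dz'=L_\ell\phi_\ell(h(t))-L_\ell u(p)=O(\ell^{-2s}).
\]
Moreover $\int|z'||G_{z'}|\,dz'\le C\int|z|\min\{1,|z|\}K_\ell\le C\lambda(\ell)$, and
\[
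 \int\chi(x,t)\,dt\le u(x)-\min_{|r|\le3\ell}u(x+re)\le\int_{-3\ell}^{3\ell}|\nabla u(x+re)|\,dr.
\]
By \eqref{harnack}, the endpoint terms are at most $C(\ell^{-2s}+\lambda(\ell)\operatorname{Lip}\eta)\,\ell\mathcal N$.
\end{proof}

\section{Rigidity at vanishing pressure}\label{sec:rigid}

In this section $s>1/2$. Fix a normalized sequence and a unit vector $e$, and write $\sT_{ee}=\sT e\cdot e$. We have $|T-T_\ell|\le C\int_{|z|>\ell/2}|\delta_zu|K$. For $|z|\le\tau R_i$, bound $\delta_zu$ by the integral of $|\nabla u|$ along the segment; larger $z$ are negligible. Letting $\tau\downarrow0$ gives $\wl{|T-T_\ell|}\le C\ell^{1-2s}\mu$. Now apply Proposition~\ref{pressure} with fixed $\ell$ and weight $\eta(\cdot/R_i)$, and then let $\eta$ decrease to the indicator of a compact set. This yields
\begin{equation}\label{qlimit}
 \wl{q_\ell},\ \wl{q_\ell^-}\le2\sT_{ee}+C\ell^{1-2s}\mu.
\end{equation}
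In particular $\sT_{ee}\ge0$, which is a weak form of Modica's inequality.

Let $M$ be large. A zero $p$ of $u$ is a \emph{center} if, for one choice of sign,
\[
 |u(p+z)-\phi(\pm z_e)|\le M^{-4}\qquad(|z|\le3M).
\]
By interpolation with the $C^2$ bound, the gradients differ by $O(M^{-2})$ for $|z|\le2M$. Thus $p$ is the only zero on $p+\R e$ within distance $2M$, and $u$ changes sign there. The segments $\{p+re:|r|<M\}$ are therefore disjoint. Call their union $\cR$. Put
\[
 H=\frac12\int\delta_zu\,z_eK(z)\,dz.
\]
On each of these segments, up to errors $O(M^{1-2s})$,
\begin{equation}\label{segment}
 \int\cE=\sigma,\qquad\int H\partial_eu=\sigma,\qquad\int T=\sigma P_e.
\end{equation}

To see this, split the kernels at $|z|=M$. On the segment, $\cE$ and $T$ differ from their values for the planar layer by $O(M^{-2s})$, and $H$ differs by $O(M^{1-2s})$. The planar integrals have tails $O(M^{1-2s})$, so it remains to compute them over $\R$. Testing the equation of $\phi$ with $r\phi'$ gives $\int W(\phi)=(2s-1)\int\cK_\phi$, that is, $\sigma=2s\int\cK_\phi$. Let $g(z)=\int(\phi(r+z_e)-\phi(r))^2dr$. Integration by parts, with $\dv(zK)=-2sK$, gives
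\[
 \int H\phi'\,dr=\frac14\int z\cdot\nabla g\,K\,dz=\sigma,\qquad
 \int T\,dr=\sigma\Id-\frac14\int z\otimes\nabla g\,K\,dz=\sigma P_e.
\]

\begin{proposition}\label{rigidity}
For each large $M$ there is $C_M$, independent of $e$ and of the sequence, such that
\begin{equation}\label{rigid}
 \wl{\one_{\cR^c}\cE}+|\sT-P_e\mu|\le CM^{1-2s}\mu+C_M\sT_{ee}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Reduction to level crossings.} By \eqref{segment} and $|T|\le C\cE$, it suffices to bound the first term. We have $Te\cdot e-\cE=\frac14\int(\delta_zu)^2\partial_e(z_eK)\,dz$. Replace $K$ by $K_\ell$, integrate by parts in $z_e$, and move the base point from $x$ to $x+z$. Passing to the weak limit and letting $\ell\to\infty$ gives $\sT_{ee}=\mu-\wl{H\partial_eu}$. By \eqref{segment},
\[
 \wl{\one_{\cR^c}\cE}\le\sT_{ee}+\wl{\one_{\cR^c}|H\partial_eu|}+CM^{1-2s}\mu.
\]
Let $Z_M=\{\phi(-M/2)\le u\le\phi(M/2)\}$. The function $H$ is bounded. Off $Z_M$, \eqref{harnack} gives $|H|\le CM(1-|u|)+CM^{1-2s}\le CM^{1-2s}$. It is therefore enough to prove
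\begin{equation}\label{crossings}
 \wl{\one_{Z_M\setminus\cR}|\partial_eu|}\le CM^{-1}\mu+C_M\sT_{ee}.
\end{equation}
By the area formula, integrating against $|\partial_eu|$ along a line amounts to summing over $\{u=t\}$ and then integrating in $t$.

\emph{Endpoints of long intervals.} Let $\ell\ge100M$. Call $x\in Z_M$ \emph{long} if, for one sign, $u(x\pm re)>u(x)$ for all $0<r\le8\ell$. Take the positive sign, the other being symmetric, and put $t=u(x)$ and
\[
 \Delta(x)=\int_{B_{4M}}|u(x+z)-\phi(\phi^{-1}(t)+z_e)|^2\,dz.
\]
Since $u$ is Lipschitz, a sufficiently small $\Delta(x)$ produces a center near $x-\phi^{-1}(t)e$ on the same line. Hence $\Delta\ge c_M$ at long points outside $\cR$.

For $|\tau|<1$ let $x_\tau=x+(\rho(t)+\tau)e$, so that $d(x_\tau,t)-\rho(t)=\tau$. Fix $z\in B_{4M}$ and put
\[
 t'=\phi(\phi^{-1}(t)+z_e),\qquad\gamma(\tau)=d(x_\tau+z',t')-\rho(t').
\]
The function $\gamma$ is $1$-Lipschitz, and $\rho(t)-\rho(t')=z_e$ because $h=\phi^{-1}$ at these levels. Also $j\ge c_M$ on $[-5M,5M]$. If $\tau\gamma(\tau)<0$, exactly one of the two sets is deep, and \eqref{gain2} gives
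\[
 Q_\tau:=Q(x_\tau,t;x_\tau+z',t')\ge c_M\min\{1,|\gamma(\tau)-\tau|\}.
\]
Using the values of $\tau$ opposite in sign to $\gamma(0)$ with $2|\tau|<\min\{1,|\gamma(0)|\}$, we get $\int_{-1}^1Q_\tau\,d\tau\ge c_M\min\{1,\gamma(0)^2\}$.

Suppose $|\gamma(0)|<1/2$, and take an endpoint that realizes $d(x_0+z',t')$. If it lies to the right, then $\gamma(\tau)<0$ for $1/2<\tau<1$, so $\int Q_\tau\,d\tau\ge c_M$. If it lies to the left, it is the point $x+z-\gamma(0)e$, so $|u(x+z)-t'|\le C|\gamma(0)|$. In all cases,
\[
 |u(x+z)-t'|^2\le C_M\int_{-1}^1Q_\tau\,d\tau.
\]
Integrate in $z$, noting that $dz_e\le C_M\,dt'$. On a fixed line and level, the windows $\{x_\tau\}$ of distinct long points with the same sign are disjoint. The area formula and \eqref{qlimit} give
\[
 \wl{\one_{\{\text{long}\}\setminus\cR}|\partial_eu|}\le C_M\wl{q_\ell}\le C_M\sT_{ee}+C_M\ell^{1-2s}\mu,
\]
with $C_M$ independent of $\ell$. Fix $\ell=\ell(M)$ so that the last coefficient is at most $M^{-1}$.

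\emph{Endpoints of short intervals.} Any other $x\in Z_M$ with $\partial_eu(x)\ne0$ is an endpoint of a component $I$ of $\{u>t\}$ on its line, where $t=u(x)$ and $|I|\le8\ell$. Consider first the components having an endpoint with $|\partial_eu|<M^{-3}$. By the area formula they contribute at most $2M^{-3}\wl{\one_{Z_M}}\le CM^{2s-3}\mu$ to \eqref{crossings}.

Otherwise $u$ falls below $t$ on both sides of $I$ with slope at least $M^{-3}$. By the $C^2$ bound there are $\kappa=\kappa(M)>0$ and two intervals of length $\kappa$, one on each side of $I$ and within distance one of it, on which $-u\ge-t+3\kappa$. Take $|z'|\le c\kappa$ and two levels in $(-t+\kappa,-t+2\kappa)$. On both lines, the superlevel sets of $-u$ contain these two intervals and miss $\overline I$. Neither set is deep at $x$. For disjoint intervals, $|\Gamma|$ is the integral of $|j'|$. Hence \eqref{gain1} gives $q_{\ell'}^-(x)\ge c_M$ for every $\ell'\ge100\ell$. These points contribute at most $C_M\wl{q^-_{\ell'}}$. Choosing $\ell'$ large in \eqref{qlimit} proves \eqref{crossings}.
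\end{proof}

\begin{corollary}\label{count}
For a flat sequence with $s>1/2$, one can let $M=M_i\to\infty$ so that the number $m_i(x')$ of centers on $S_i(x')$ satisfies
\[
 \sigma m_i/a_i\to\theta,\qquad a_i^{-1}\int_{S_i(x')\setminus\cR}\cE\to0\qquad\text{in measure on }B_1'.
\]
\end{corollary}
\begin{proof}
Here $\sT_{ee}=0$. If $M_i$ increases slowly enough, \eqref{rigid} gives $\wl{\one_{\cR^c}\cE}=0$. Segments of $\cR$ near the ends of $S_i(x')$ are negligible, because $\spt\mu=e^\perp$. Apply \eqref{segment} and Lemma~\ref{flat}.
\end{proof}

\section{Rectifiability and the lower energy bound}\label{sec:density}

We return to $1/2\le s<1$ and use two results from geometric measure theory. By De Philippis and Rindler \cite[Theorem~1.1]{DPR}, the polar of a divergence-free $n\times n$ matrix measure is a singular matrix almost everywhere on the Lebesgue-singular part of that measure. By Allard's rectifiability theorem \cite[5.5]{Allard72}, a stationary $(n-1)$-varifold with positive density almost everywhere is rectifiable.

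\begin{proposition}\label{rect}
Suppose that a normalized sequence has $\liminf_{r\downarrow0}r^{1-n}\mu(B_r(x))>0$ at each $x\in\spt\mu$. Then $\mu$ is the weight of a stationary rectifiable $(n-1)$-varifold, and $\sT=P_{\nu(x)}\mu$, where $\nu$ is its unit normal.
\end{proposition}
\begin{proof}
Write $\sT=A\mu$. Let $s>1/2$. Applying \eqref{rigid} to countably many $M$ and a countable dense set of directions gives, for $\mu$-almost every $x$,
\[
 |A(x)-P_e|\le CM^{1-2s}+C_MA(x)e\cdot e\quad\text{for all }e\text{ and all large integers }M.
\]
The density hypothesis makes $\mu$ singular with respect to Lebesgue measure. Thus $A(x)$ has a unit null vector $e(x)$ almost everywhere, and $M\to\infty$ gives $A(x)=P_{e(x)}$.

Let $s=1/2$. Then $\wl\cK=\mu$, so $\Id-A$ is nonnegative with trace one by Lemma~\ref{limits}(ii). Its spectral decomposition writes $A$ as a convex combination of projections $P_e$.

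In both cases there is a varifold with weight $\mu$ and first variation $Y\mapsto\int DY:d\sT=0$. Allard's theorem finishes the proof.
\end{proof}

In this situation $\mu$ has, at almost every $x$, a tangent plane $e^\perp$ with some multiplicity $\theta>0$, and $x$ is a Lebesgue point of $A$. If $\varrho_i\downarrow0$ slowly enough, then
\begin{equation}\label{blowup}
 u_i(R_ix+\cdot),\quad\text{with radii }\varrho_iR_i\text{ and the same }a_i,\quad\text{is a flat sequence.}
\end{equation}

\begin{lemma}\label{hit}
A flat sequence satisfies $\liminf_iR_i^{1-n}\int_{B_{4R_i}}W(u_i)>0$.
\end{lemma}
\begin{proof}
Let $S_i^*(x')$ be the segment concentric with $S_i(x')$ and twice as long. If it meets $Z$, then $\int_{S_i^*}W(u_i)\ge c$. So it suffices to show that the measure of those $x'$ for which it misses $Z$ tends to zero. For $s>1/2$ this follows from Corollary~\ref{count}.

Let $s=1/2$. If $S_i^*$ misses $Z$, then $\bar u_i$ is constant on it, and \eqref{trunc} gives
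\[
 \int_{S_i}\big(\cK^e+W(u_i)\big)\le C\int_{S_i^*}W(u_i)+C.
\]
By Definition~\ref{normalized}, the right side is $o(a_i)$ in $L^1(B_1')$. Lemma~\ref{flat} and $\theta>0$ give the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
We may increase $b$ to the value fixed in Section~\ref{sec:local}. Suppose that the first inequality fails. Then there are $\tau_i\to0$ and solutions in $B_{2R_i}$ with $0\in Z$ and $\Theta(0,R_i)<\tau_i$. We may also assume that
\begin{equation}\label{pick}
 \Theta(y,r)\ge\tau_i\quad\text{for all }y\in Z\cap B_{R_i/2}\text{ and }4\le r\le R_i/4.
\end{equation}
Indeed, a pair $(y,r)$ violating \eqref{pick} can replace $(0,R_i)$, and this can happen only finitely often.

Since $\int_{B_1}W(u_i)\ge c$, we have $R_i\to\infty$. Put $a_i=\tau_i\lambda(R_i)$. By \eqref{upper} and \eqref{start}, the sequence is normalized on $B_{1/2}$. Let $y_i\in Z$ with $y_i/R_i\to x\in B_{1/2}$, and let $\varrho>0$ be small. For large $i$,
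\[
 \int_{B_{\varrho R_i}(y_i)}\cE\ge c\,a_i(\varrho R_i)^{n-1}.
\]
For $s>1/2$ this is \eqref{pick}. For $s=1/2$ it follows from \eqref{pick}, \eqref{logsum} and $a_i\to\infty$. Thus $0\in\spt\mu$, and Proposition~\ref{rect} applies by Lemma~\ref{limits}(iii). Form the flat sequence \eqref{blowup} so slowly that $\tau_i\varrho_i^{1-n}\to0$. It contradicts Lemma~\ref{hit}.

The second inequality follows from the first, together with \eqref{logsum} when $s=1/2$ and $R$ is large.
\end{proof}

\section{Separation of layers and proof of the main theorem}\label{sec:integral}

\subsection{The potential energy in the logarithmic regime}
The following covering argument is borrowed from Ginzburg--Landau theory; compare \cite{BBM}.

\begin{lemma}\label{potential}
Let $s=1/2$ and let $R$ be large. If $u$ is a solution in $B_{8R}$ with $\int_{B_{4R}}\cE\le\Lambda R^{n-1}\log R$, then $\int_{B_R}W(u)\le C_\Lambda R^{n-1}$.
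\end{lemma}
\begin{proof}
At distance at least $\sqrt R$ from $Z$, Lemma~\ref{pointwise} gives $W(u)\le C/R$. For each $x\in Z\cap B_{2R}$, \eqref{logsum} provides $r\in[\sqrt R,R/30]$ with $\Theta(x,5r)\le C_\Lambda$. By Theorem~\ref{density},
\[
 \int_{B_{5r}(x)}W(u)\le C_\Lambda r^{n-1}\le\frac{C_\Lambda}{\log R}\int_{B_r(x)}\cE.
\]
The balls $B_r(x)$ cover the rest of $B_R$. Sum over a disjoint Vitali subfamily.
\end{proof}

\subsection{Integer multiplicity of flat limits}
Consider a flat sequence with $a_i/\lambda(R_i)\to1$. By Theorem~\ref{density}, $Z\cap B_{4R_i}$ lies in a slab $|x_e|\le o(R_i)$. Within this ball, $u_i$ has a constant sign on each side of the slab. We may assume that the two signs do not depend on $i$.

\begin{proposition}\label{integer}
For such a sequence, $\theta=\sigma m$ with a positive integer $m$, and $m$ is odd exactly when the two signs differ. Along a subsequence, $u_i$ takes every value of $[-b,b]$ in $B_{4R_i}$.
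\end{proposition}
\begin{proof}
\emph{The case $s>1/2$.} By Corollary~\ref{count}, choose segments $S_i$ with $\sigma m_i\to\theta$ and $\int_{S_i\setminus\cR}W(u_i)\to0$. Then $m_i$ is eventually a positive integer $m$. Every zero on $S_i$ lies within $o(1)$ of $S_i\cap\cR$, and so must be a center. Thus $m$ counts the sign changes on $S_i$. Near a center $u_i$ approaches the layer, which gives the last assertion.

\emph{Choice of a line when $s=1/2$.} We drop the index $i$. Apply Proposition~\ref{pressure} with $\ell=R$ and a weight equal to one on $B_{2R}$. With Lemma~\ref{limits}(i), it gives $\int_{B_{2R}}(q_R+q_R^-)\le CR^{n-1}\log^2R$. By Lemmas~\ref{flat} and~\ref{potential} and Chebyshev's inequality, there is $x'\in B_1'$ such that $S=S(x')$ and $f(r)=u(Rx'+re)$ satisfy
\begin{equation}\label{line}
\begin{gathered}
 \int_S\cK^e=(\theta+o(1))\log R,\qquad\int_S\cK^\perp=o(\log R),\\
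 \int_{-2R}^{2R}W(f)\le C,\qquad\int_S(q_R+q_R^-)\le C\log^2R.
\end{gathered}
\end{equation}
Here $C$ may depend on $\theta$.

Call a component of $\{|f|>b\}\cap(-2R,2R)$ a \emph{block} if its length is at least one. By the third bound, $\{|f|\le b\}$ is covered by boundedly many unit intervals. Hence there are boundedly many blocks, and their complement has bounded length. Along a subsequence their number and signs are fixed, and each block $G$ has an \emph{exponent} $\lim\log|G|/\log R\in[0,1]$. The two outermost blocks have exponent one. For $0<\alpha\le1$, let $m(\alpha)$ be the number of sign changes in the ordered list of blocks with exponent at least $\alpha$.

By \eqref{trunc}, $f$ is at bounded $L^2$ distance from the step function given by the signs of the blocks. If $|\varrho|=R^\alpha$ and $\alpha\in(0,1)$ is not an exponent, it follows that
\[
 \int_{-R}^R(f(r+\varrho)-f(r))^2\,dr=4|\varrho|\,(m(\alpha)+o(1)).
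\]
For all $|\varrho|\le R$ this integral is at most $C\min\{|\varrho|,\varrho^2\}$. Since $c_{1,1/2}=1/\pi$, dominated convergence gives
\begin{equation}\label{average}
 \theta=\frac2\pi\int_0^1m(\alpha)\,d\alpha.
\end{equation}
All assertions follow once we show that $m(\alpha)$ is constant.

\emph{Consequences of a jump.} Suppose that $m(\alpha)>m(\alpha+)$ for some $\alpha\in(0,1)$. Then there are two blocks $G^-<G^+$, consecutive among those with exponent greater than $\alpha$, such that inserting the blocks of exponent $\alpha$ between them adds at least two sign changes. Their distance is $R^{\alpha+o(1)}$. Passing to $-u$ and $q_R^-$ if necessary, assume that $G^+$ is positive. In the enlarged list from $G^-$ to $G^+$, some positive block is directly followed by a negative one. Let $p$ be the right endpoint of that positive block, and $p^+$ the left endpoint of $G^+$.

Choose $\beta$ strictly between $\alpha$ and the exponent of $G^+$. Choose $\tau>0$ so that $(3n+1)\tau<\beta-\alpha$, and so that $\alpha-2\tau$ is positive and exceeds every exponent below $\alpha$. For $R^{\alpha-2\tau}\le\varrho\le R^{\alpha-\tau}$,
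\[
 f>b\ \text{on }(p-\varrho,p),\qquad f<-b\ \text{on }(p+\varrho,p+2\varrho).
\]
Averaging over this range with respect to $d\varrho/\varrho$ and using the second bound in \eqref{line}, we find such a $\varrho$ with
\[
 \int_{|z'|<\varrho}\int_S(\delta_{z'}u)^2=o(\varrho^n).
\]
Recall that $b\ge3/4$. For at least half of these $z'$, the function $g(r)=u(Rx'+z'+re)$ therefore exceeds $1/2$ on half of $(p-\varrho,p)$, and $g(p_*)<-1/2$ at some $p_*\in(p+\varrho,p+2\varrho)$.

\emph{The pressure along the long block.} Fix such a $z'$ and two levels $t,t'\in(-1/2,1/2)$. Apply Lemma~\ref{interval} to $\{f>t\}$ and $\{g>t'\}$, with the origin placed at any $r_0\in(p^+,p^++R^\beta)$. Neither set is deep, since both miss $p_*$ and $r_0-p_*\le2R^\beta<\ell$.

Let $J=(r_1,r_2)$ be the component of the first set that contains $G^+$. We have $p_*<r_1\le p^+$ and $r_2-p^+\gg R^\beta$, so its midpoint lies to the right of $r_0$. The components of the second set below $p_*$ lie to the left of both $r_0$ and $J$. By \eqref{gain1},
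\[
 Q\ge\int_{(p-\varrho,p)\cap\{g>1/2\}}\big(j(r_1-r)-j(r_2-r)\big)\,dr\ge c\varrho\,R^{-(n+1)(\alpha+\tau)}.
\]
Integrating in $t$, $t'$, $z'$ and $r_0$ gives
\[
 \int_Sq_R\ge cR^\beta\varrho^nR^{-(n+1)(\alpha+\tau)}\ge cR^{\beta-\alpha-(3n+1)\tau}.
\]
This contradicts the last bound in \eqref{line}. Thus $m(\alpha)$ is a constant $m$, and \eqref{average} gives $\theta=\sigma m$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider the solutions $u_i(\varepsilon_i\,\cdot)$ with $R_i=1/\varepsilon_i$ and $a_i=\lambda(R_i)$. Then $[\cE]_i\,dx=\mu_i$. The functions $\varepsilon_i^{-1}W(u_i)$ are bounded in $L^1_{\rm loc}(\Omega)$, by hypothesis if $s>1/2$ and by Lemma~\ref{potential} if $s=1/2$. Thus the sequence is normalized. By \eqref{trunc}, $\bar u_i$ is bounded in $BV_{\rm loc}$ and $u_i-\bar u_i\to0$ in $L^2_{\rm loc}$. This gives the limit $u_0$.

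Theorem~\ref{density} shows that $\mu(\overline{B_r}(x))\ge cr^{n-1}$ for small $r$ at every subsequential limit $x\in\Omega$ of points of $\{|u_i|\le b\}$. As $b$ may be arbitrarily close to one, $|u_i|\to1$ locally uniformly off $\spt\mu$. By Lemma~\ref{limits}(iii), the density bound holds at every point of $\spt\mu$. Proposition~\ref{rect} therefore applies. At $\mu$-almost every point, Proposition~\ref{integer} for the sequence \eqref{blowup} shows that the multiplicity belongs to $\sigma\mathbb N$. Hence $\mu=\sigma\|V\|$ with $V$ stationary and integral. Taking the trace in Lemma~\ref{limits}(ii) gives $2s\wl\cK=\mu$, which completes (i).

Let $|t|\le b$, and suppose that along a subsequence $\{u_i=t\}$ avoids a ball meeting $\spt\mu$. The blow-up \eqref{blowup} of that subsequence at a suitable point of the ball contradicts the last assertion of Proposition~\ref{integer}. This proves (ii).

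Finally, $\partial^*\{u_0=1\}\subset\spt\mu$, and the density bound shows that $\mu$-null subsets of $\spt\mu$ are $\cH^{n-1}$-null. At $\cH^{n-1}$-almost every $x$, the blow-ups of $u_0$ converge in $L^1_{\rm loc}$, to a nonconstant limit if $x\in\partial^*\{u_0=1\}$ and to a constant otherwise. Choose $\varrho_i$ in \eqref{blowup} so slowly that the rescaled $u_i$ have the same limit. The parity statement of Proposition~\ref{integer} gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{entire}]
We may assume that the lower limit is finite and is attained along $R_i\to\infty$. Apply Theorem~\ref{main} to $u(R_i\,\cdot)$ in $B_1$. Since $|u|<1$ somewhere, part (ii) gives $0\in\spt\|V\|$. The monotonicity formula for stationary integral varifolds yields $\|V\|(B_1)\ge|B_1^{n-1}|$. Lower semicontinuity of mass concludes the proof.
\end{proof}

\begin{remark}
The results are interior statements for scalar solutions with values in $[-1,1]$. Lemma~\ref{interval} needs a kernel that is even and decreasing along each line, measured from the point nearest the origin. Anisotropic kernels, systems, forcing terms and boundary behavior are not treated.
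\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{AB} G. Alberti and G. Bellettini, \emph{A nonlocal anisotropic model for phase transitions. I. The optimal profile problem}, Math. Ann. \textbf{310} (1998), 527--560.
\bibitem{ABS} G. Alberti, G. Bouchitt\'e and P. Seppecher, \emph{Phase transition with the line-tension effect}, Arch. Ration. Mech. Anal. \textbf{144} (1998), 1--46.
\bibitem{Allard72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.
\bibitem{Allard86} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. \textbf{44} (1986), 1--28.
\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu, \emph{$H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg--Landau equation}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{99} (2004), 1--115.
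\bibitem{Brock} F. Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. \textbf{172} (1995), 25--48.
\bibitem{CC} X. Cabr\'e and E. Cinti, \emph{Sharp energy estimates for nonlinear fractional diffusion equations}, Calc. Var. Partial Differential Equations \textbf{49} (2014), 233--269.
\bibitem{CS1} X. Cabr\'e and Y. Sire, \emph{Nonlinear equations for fractional Laplacians, I}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{31} (2014), 23--53.
\bibitem{CS2} X. Cabr\'e and Y. Sire, \emph{Nonlinear equations for fractional Laplacians II}, Trans. Amer. Math. Soc. \textbf{367} (2015), 911--941.
\bibitem{CSM} X. Cabr\'e and J. Sol\`a-Morales, \emph{Layer solutions in a half-space for boundary reactions}, Comm. Pure Appl. Math. \textbf{58} (2005), 1678--1732.
\bibitem{CDL} Y. Chen, W. Dai and Y. Li, \emph{Convergence of phase interfaces for quasilinear Allen--Cahn equations}, arXiv:2612.01616.
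\bibitem{DPR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.
\bibitem{DRP} A. De Rosa and A. Pigati, \emph{Anisotropic min-max via phase transitions}, arXiv:2512.07039.
\bibitem{HLZ} H. Hu, Z. Long and W. Zou, \emph{Weighted potential and Green systems with Dini coefficients and primitive growth}, arXiv:2610.26656.
\bibitem{HT} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000), 49--84.
\bibitem{Kumar} A. Kumar, \emph{Convergence of interfaces in boundary reactions}, arXiv:2306.00232.
\bibitem{MW} L. Mei and J. Wei, \emph{A proof of the fractional Lane--Emden conjecture}, arXiv:2610.10188.
\bibitem{MS} V. Millot and Y. Sire, \emph{On a fractional Ginzburg--Landau equation and $1/2$-harmonic maps into spheres}, Arch. Ration. Mech. Anal. \textbf{215} (2015), 125--210.
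\bibitem{MSW} V. Millot, Y. Sire and K. Wang, \emph{Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces}, Arch. Ration. Mech. Anal. \textbf{231} (2019), 1129--1216.
\bibitem{Modica} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 679--684.
\bibitem{OpenAI} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem{PS} A. Pigati and D. Stern, \emph{Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices}, Ars Inven. Anal. (2023).
\bibitem{RS} X. Ros-Oton and J. Serra, \emph{The Dirichlet problem for the fractional Laplacian: regularity up to the boundary}, J. Math. Pures Appl. \textbf{101} (2014), 275--302.
\bibitem{SV1} O. Savin and E. Valdinoci, \emph{$\Gamma$-convergence for nonlocal phase transitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012), 479--500.
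\bibitem{SV2} O. Savin and E. Valdinoci, \emph{Density estimates for a variational model driven by the Gagliardo norm}, J. Math. Pures Appl. \textbf{101} (2014), 1--26.
\end{thebibliography}
\end{document}
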